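\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ave}{\mathbb{E}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\strong}{\mathrm{Str}}
\newcommand{\forb}{\mathrm{Forb}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\by}{\mathbf{y}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Tower-type bounds for the Ne\v{s}et\v{r}il--R\"odl Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification}: 05D10, 05C55.}
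\thanks{\textit{Key words}: Ramsey classes, irreducible structures, strong subtrees, measurable events.}

\begin{abstract}
A relational structure is called irreducible if any two of its vertices appear together in a related tuple. Given finite ordered structures $A$ and $B$ and a number $r$ of colors, the Ne\v{s}et\v{r}il--R\"odl Theorem provides a structure $C$, all of whose irreducible substructures embed into $B$, such that every $r$-coloring of the copies of $A$ in $C$ is constant on some copy of $B$. We estimate how large $C$ has to be.

We show that if $|A|=k$ and $|B|=m$, then $|C|$ can be bounded by a tower of $O(k^2)$ exponentials on top of $m+r$. For every class defined by finitely many forbidden irreducible structures in a finite language, $O(k)$ exponentials suffice, and this is optimal up to the constant. A similar bound is obtained for metric spaces. The proof replaces the Hales--Jewett Theorem by a correlation estimate for events indexed by trees.
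\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $R_k(m,r)$ be the least $N$ such that every $r$-coloring of the $k$-element subsets of $[N]=\{1,\dots,N\}$ has a monochromatic set of size $m$. Set $\tw_0(x)=x$ and $\tw_{j+1}(x)=2^{\tw_j(x)}$. The work of P. Erd\H{o}s, A. Hajnal and R. Rado \cite{ER,EHR} (see \cite[\S 4.7]{GRS}) gives the following.
\medskip

\noindent\textit{For fixed $k\ge2$ and $r\ge4$ we have $R_k(m,r)=\tw_{k-1}\big(\Theta(m)\big)$.}
\medskip

\noindent Thus the number of exponentials is governed by the size of the objects being colored, and not by the size of the object we are looking for.

Suppose now that the sets carry a structure. For finite linearly ordered relational structures $A,B,C$ we write $C\to(B)^A_r$ if for every $r$-coloring of the copies of $A$ in $C$ there is a copy of $B$ in $C$ in which all copies of $A$ have the same color. (Copies are always induced.) The basic theorem of structural Ramsey theory, due to J. Ne\v{s}et\v{r}il and V. R\"odl \cite{NR1}, says that such a $C$ always exists, and that it can be chosen to omit every irreducible structure omitted by $B$. The first assertion was found independently by F. Abramson and L. Harrington \cite{AH}. The theorem contains the induced Ramsey theorems and the theorem of J. Folkman \cite{Fo}, and it underlies much of the theory of Ramsey classes and its applications to topological dynamics \cite{HK,HN,KPT}.

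Does the number of exponentials still depend only on $|A|$? The known proofs, including the partite construction \cite{NR2} and the argument of H. J. Pr\"omel and B. Voigt \cite{PV}, rest on the Hales--Jewett Theorem or on product Ramsey theorems, and the number of exponentials they accumulate grows with $B$. For graphs one can also use Milliken's Theorem \cite{Mi}, but the published bounds for it \cite{So} are not elementary either.

Good estimates are known when $A$ is a single edge. D. Conlon, D. Dellamonica, S. La Fleur, V. R\"odl and M. Schacht \cite{CDLRS} bounded the induced Ramsey numbers of uniform hypergraphs in terms of the classical ones. Exponential-type bounds for Folkman numbers were obtained by V. R\"odl, A. Ruci\'nski and M. Schacht \cite{RRS}, and exponential bounds for the induced Ramsey numbers of graphs appear in \cite{ACDFM}. These proofs use random host structures. For general $A$ we are not aware of any earlier bound by a tower whose height depends only on $A$, even for graphs.

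\subsection{The main results}

We answer the above question affirmatively. A structure is \textit{irreducible} if any two distinct vertices appear together in a tuple of one of its relations; the linear order is not counted as a relation.

\subsubsection{Relational structures}

\begin{thm}\label{t1}
There is an absolute integer constant $c$ with the following property. Let $q\in\{2,3,\dots\}\cup\{\infty\}$, and consider a relational language all of whose symbols have arity at most $q$. Let $A$ and $B$ be ordered structures in this language with $1\le|A|=k\le|B|=m$, and let $r\ge2$. Then there is an ordered structure $C$ such that $C\to(B)^A_r$, every irreducible substructure of $C$ with at most $q$ vertices embeds into $B$, and
\begin{equation}\label{e1}
|C|\le\tw_{ck\min\{k,q\}}(m+r).
\end{equation}
\end{thm}

The case $q=\infty$ is the full Ne\v{s}et\v{r}il--R\"odl Theorem, with the bound $\tw_{ck^2}(m+r)$ regardless of the language.

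For a family $\mathcal F$ of irreducible ordered structures, let $\forb(\mathcal F)$ be the class of finite ordered structures containing no copy of a member of $\mathcal F$. Let $\mathrm{NR}_{\mathcal F}(k,m,r)$ be the least $n$ such that for all $A,B\in\forb(\mathcal F)$ with $|A|=k$ and $|B|=m$ there is $C\in\forb(\mathcal F)$ with $|C|\le n$ and $C\to(B)^A_r$. When $\mathcal F$ and the language are finite, Theorem \ref{t1} determines the tower height up to a constant factor.

\begin{cor}\label{c2}
Let $\mathcal F$ be a finite family of finite irreducible ordered structures in a finite language, and assume that $\forb(\mathcal F)$ has a non-empty member. Then there is a constant $c_{\mathcal F}$ such that for all $m\ge k\ge1$ and $r\ge2$,
\begin{equation}\label{e2}
R_k(m,r)\le\mathrm{NR}_{\mathcal F}(k,m,r)\le\tw_{c_{\mathcal F}k}(m+r).
\end{equation}
\end{cor}

\subsubsection{Metric spaces}

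Ne\v{s}et\v{r}il \cite{Ne} proved the Ramsey property of finite ordered metric spaces by iterating the partite construction. Our method applies to this class as well.

\begin{thm}\label{t3}
There is an absolute integer constant $c$ with the following property. Let $\Delta\ge1$ and $r\ge2$ be integers, and let $A$ and $B$ be ordered metric spaces with $1\le|A|=k\le|B|=m$ whose non-zero distances lie in $[1,\Delta]$. Then there is an ordered metric space $C$, with non-zero distances in $[1,\Delta]$, such that $C\to(B)^A_r$ and $|C|\le\tw_{ck\Delta}(m+r)$.
\end{thm}

\subsection{Outline of the proofs}

Our starting point is an idea of P. Dodos, V. Kanellopoulos and K. Tyros \cite{DKT1}. By applying a second moment argument to one branching direction at a time, they showed that events of measure at least $\ee$ indexed by a tall tree have, on some strong subtree, joint probability at least a fixed \textit{power} of $\ee$. Losses of this form can be compounded any number of times at the price of boundedly many exponentials. We use this to prove a product theorem whose tower height does not depend on the number of factors.

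To state it, call a vector strong subtree of height $2$ a \textit{fork}, and an element of the level product a \textit{point}; see \S 2 for definitions. Let $\bT_1,\dots,\bT_g$ be vector dyadic trees. A \textit{test} on $(\bT_1,\dots,\bT_g)$ is a map
\begin{equation}\label{e3}
\varphi:\prod_{i\in G}\strong_2(\bT_i)\times\prod_{i\in[g]\setminus G}\otimes\bT_i\to[n],
\end{equation}
where $G=G(\varphi)\subseteq[g]$. So $\varphi$ reads a fork in each factor from $G$ and a point in each of the other factors. Its \textit{rank} is $|G|$. A test restricts to a test on any sequence of vector strong subtrees of $\bT_1,\dots,\bT_g$.

\begin{prop}\label{p4}
There is an absolute integer constant $c$ with the following property. Let $k\ge1$, $n\ge4$ and $d,g\in[n]$. Let $\bT_1,\dots,\bT_g$ be vector dyadic trees of dimension $d$ and height at least $\tw_{ck}(n)$. Then for every family of at most $n$ tests of rank at most $k$, with values in $[n]$, there are forks $\bF_i\in\strong_2(\bT_i)$ such that each test in the family is constant on $(\bF_1,\dots,\bF_g)$.
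\end{prop}

Proposition \ref{p4} is a relative of the cube lemma of S. Shelah \cite{Sh}, where the tower height is about $g$. Its proof lowers the rank in rounds, as in the argument of Erd\H{o}s and Rado \cite{ER}. Within a round we keep a dense set of values for the factors not yet treated; a similar use of density appears in Conlon's work on combinatorial lines of length three \cite{Co}.

To deduce Theorem \ref{t1} we begin, as in the partite construction, by placing a copy of $B$ on each $m$-element subset of $[N]$. We identify parts of these copies so that the resulting abstract object has the Ramsey property, although it is not a structure. We then add labels to the copies. Proposition \ref{p4} shows that the Ramsey property survives, while the labels force copies which overlap to be more and more compatible. After $O(\min\{k,q\})$ repetitions we can read off the structure $C$. The idea of recovering relations from auxiliary coordinates goes back to \cite{AH}.

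\subsection{Organization of the paper}

Notation is fixed in \S 2, and Proposition \ref{p4} is proved in \S 3. The labelling operation is studied in \S 4. It is applied in \S 5 to Theorem \ref{t1} and Corollary \ref{c2}, and in \S 6 to Theorem \ref{t3}.

\section{Background material}

The uniform average over a finite set is denoted by $\ave$. The letters $c,c_1,c_2,\dots$ stand for absolute positive integers.

\subsection{Towers}

Any fixed expression built from positive integer variables and constants by addition, multiplication and exponentiation is at most $\tw_c(x)$, where $x$ is the largest variable and $c$ depends only on the expression. The only Ramsey-type result that we use without proof is the bound of Erd\H{o}s and Rado \cite{ER}, in the weak form
\begin{equation}\label{e4}
R_k(m,r)\le\tw_{ck}(m+r).
\end{equation}

\subsection{Dyadic trees and strong subtrees}

A \textit{dyadic tree} $T$ of height $h$ is a complete binary tree with levels $T(0),\dots,T(h-1)$, in which the two immediate successors of each non-leaf node are called its $0$-successor and its $1$-successor. A \textit{strong subtree} of height $s$ with level set $\{\ell_0<\dots<\ell_{s-1}\}$ is a set $S=S(0)\cup\dots\cup S(s-1)$ such that $S(j)\subseteq T(\ell_j)$, the set $S(0)$ is a singleton, and $S(j+1)$ consists of exactly one node above (or equal to) each immediate successor in $T$ of each node of $S(j)$. It is again a dyadic tree.

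\subsection{Vector trees, points and forks}

A \textit{vector dyadic tree} of dimension $d$ and height $h$ is a sequence $\bT=(T_1,\dots,T_d)$ of dyadic trees of height $h$. We write $\otimes\bT(\ell)=T_1(\ell)\times\dots\times T_d(\ell)$ and $\otimes\bT=\bigcup_{\ell<h}\otimes\bT(\ell)$. The elements of $\otimes\bT$ are the \textit{points} of $\bT$. Following H. Furstenberg and B. Weiss \cite{FW}, we equip $\otimes\bT$ with the probability measure $\nu_{\bT}$ obtained by choosing a uniform level and then a uniform point of that level.

A \textit{vector strong subtree} is a sequence of strong subtrees of $T_1,\dots,T_d$ with a common level set, and $\strong_s(\bT)$ is the set of those of height $s$. A \textit{fork} is an element $\bF=(F_1,\dots,F_d)$ of $\strong_2(\bT)$. The two leaves of $F_i$ are denoted by $F_i^0$ and $F_i^1$. Since a fork is determined by its leaves, $\bT$ has at most $4^{dh}$ forks; it also has at most $4^{dh}$ points.

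For a point $\bt=(t_1,\dots,t_d)$ below the top level, let $\bT/\bt$ be the vector dyadic tree of dimension $2d$ formed by the full subtrees rooted at the immediate successors of $t_1,\dots,t_d$. Its points have the form $\by=(y_i^0,y_i^1)_{i\in[d]}$, where $y_i^p$ lies above the $p$-successor of $t_i$. The \textit{corners} of $\by$ are the points $\by^{\alpha}=(y_1^{\alpha_1},\dots,y_d^{\alpha_d})$ of $\bT$, where $\alpha\in\{0,1\}^d$.

We shall build subtrees as follows. Suppose that
\begin{equation}\label{e5}
\bT_0=\bT,\qquad \bt_j\in\otimes\bT_j,\qquad \bT_{j+1}=\bT_j/\bt_j\qquad(0\le j<s).
\end{equation}
Then the $d2^j$ entries of $\bt_j$ form the $j$-th level of some $\bS\in\strong_s(\bT)$. The points of $\otimes\bS(j)$ are exactly those obtained from $\bt_j$ by passing $j$ times to a corner.

\section{Proof of Proposition \ref{p4}}

In \S 3.1 and \S 3.2 we prove the form of the correlation estimate of \cite{DKT1} that we need. For products of trees, the existence of some positive lower bound is due to Dodos, Kanellopoulos and Tyros \cite{DKT2}; we need a power of $\ee$, so we include a proof. In \S 3.3 we color forks, and in \S 3.4 we complete the argument.

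\subsection{An energy estimate}

Let $\bT$ have dimension $d$, and let $f:\otimes\bT(\ell')\to[0,1]$. For a point $\bt$ of level $\ell<\ell'$, let $\bar f(\bt)$ be the average of $f$ over the points above $\bt$, and set
\[ \Lambda f(\bt)=\ave_{\by}\prod_{\alpha\in\{0,1\}^d}f(\by^\alpha), \]
where $\by$ ranges over the points of $\bT/\bt$ whose entries lie at level $\ell'$ of $\bT$.

\begin{lem}\label{l5}
With the above notation,
\[ \sum_{\ell<\ell'}\ave_{\bt\in\otimes\bT(\ell)}\max\big\{\bar f(\bt)^{2^d}-\Lambda f(\bt),0\big\}\le4^d. \]
\end{lem}

\begin{proof}
For $\ell_1,\dots,\ell_d\le\ell'$ choose, independently for each $i$, a uniform node of $T_i(\ell_i)$ and two independent uniform nodes $y_i^0,y_i^1\in T_i(\ell')$ above it. Let $Q(\ell_1,\dots,\ell_d)\in[0,1]$ be the expectation of $\prod_\alpha f(\by^\alpha)$.

If all pairs except the $i$-th are fixed, this product has the form $H(y_i^0)H(y_i^1)$. For $t_i\in T_i(\ell_i)$ let $m_0,m_1$ be the averages of $H$ above the two immediate successors of $t_i$. Raising $\ell_i$ by one changes $Q$ by the expectation of
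\[ \frac{m_0^2+m_1^2}{2}-\Big(\frac{m_0+m_1}{2}\Big)^2=\Big(\frac{m_0-m_1}{2}\Big)^2. \]
Hence $Q$ is non-decreasing in each variable. In particular, when $\ell_1=\dots=\ell_d=\ell$, this expectation is at most $e_\ell=Q(\ell+1,\dots,\ell+1)-Q(\ell,\dots,\ell)$. Note that $\sum_{\ell<\ell'}e_\ell\le1$.

For $\bt\in\otimes\bT(\ell)$ and $0\le i\le d$, let $\Lambda_i(\bt)$ be the expectation of $\prod_\alpha f(\by^\alpha)$ when the nodes $y_j^p$ are independent, and $y_j^p$ is uniform above the $p$-successor of $t_j$ if $j\le i$ and uniform above $t_j$ if $j>i$. Then $\Lambda_d(\bt)=\Lambda f(\bt)$. Applying the Cauchy--Schwarz inequality once in each coordinate gives $\Lambda_0(\bt)\ge\bar f(\bt)^{2^d}$.

The difference $\Lambda_{i-1}(\bt)-\Lambda_i(\bt)$ is the expectation, over the pairs other than the $i$-th, of
\[ \Big(\frac{m_0+m_1}{2}\Big)^2-m_0m_1=\Big(\frac{m_0-m_1}{2}\Big)^2, \]
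so it is non-negative. The law of these other pairs has density at most $4^{i-1}$ with respect to the law used in $Q(\ell,\dots,\ell)$. Therefore $\ave_{\bt}\big(\Lambda_{i-1}(\bt)-\Lambda_i(\bt)\big)\le4^{i-1}e_\ell$. Summing over $i$ and $\ell$ gives the result.
\end{proof}

\subsection{Joint probabilities}

Let $\mathcal A=\{A_{\bt}:\bt\in\otimes\bT\}$ be a family of events in a probability space $(\Omega,\Sigma,\mu)$. Its \textit{weight} is
\[ w(\mathcal A)=\sum_\ell\ave_{\bt\in\otimes\bT(\ell)}\,\mu(A_{\bt}). \]
For $\bt$ below the top level, let $\mathcal A/\bt$ be the family assigning to $\by\in\otimes(\bT/\bt)$ the event $A_{\bt}\cap\bigcap_\alpha A_{\by^\alpha}$.

\begin{lem}\label{l6}
Let $0<\ee\le1/4$, $\delta=\ee^{8^d}$ and let $h\ge1/\delta$ be an integer. If $\bT$ has dimension $d$ and height at most $h$, and $w(\mathcal A)\ge\ee h$, then $w(\mathcal A/\bt)\ge\delta h$ for some point $\bt$.
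\end{lem}

\begin{proof}
Choose $\omega\in\Omega$ and a uniform branch in each of the $d$ trees, all independently. The branches determine one point at each level. Let $Z$ count those of these points $\bt$ for which $\omega\in A_{\bt}$. Then $\ave Z\ge\ee h\ge2$, so by convexity $\ave\binom Z2\ge(\ee h/2)^2$.

Let $f_{\ell',\omega}$ be the indicator of $\{\bs\in\otimes\bT(\ell'):\omega\in A_{\bs}\}$. Then
\[ \ave\binom Z2=\sum_{\ell<\ell'}\int\ave_{\bt\in\otimes\bT(\ell)}\mathbf 1_{A_{\bt}}(\omega)\,\bar f_{\ell',\omega}(\bt)\,d\mu(\omega). \]
There are at most $h^2$ pairs $(\ell,\ell')$. By Jensen's inequality, replacing $\bar f$ by $\bar f^{\,2^d}$ leaves a sum of at least $h^2(\ee/2)^{2^{d+1}}$. Applying Lemma \ref{l5} for each $\ell'$ and $\omega$, we obtain
\begin{align*}
\sum_\ell\ave_{\bt\in\otimes\bT(\ell)}w(\mathcal A/\bt)&=\sum_{\ell<\ell'}\int\ave_{\bt\in\otimes\bT(\ell)}\mathbf 1_{A_{\bt}}(\omega)\,\Lambda f_{\ell',\omega}(\bt)\,d\mu(\omega)\\
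&\ge h^2(\ee/2)^{2^{d+1}}-4^dh.
\end{align*}
As $\ee/2\ge2\ee^2$ and $2^{d+2}\le8^d$, we have $(\ee/2)^{2^{d+1}}\ge2^{2^{d+1}}\delta\ge(4^d+1)\delta$. Also $h\le\delta h^2$. So the right-hand side is at least $\delta h^2$, and the lemma follows by averaging.
\end{proof}

We set $p(d,s)=8^{d2^s}$.

\begin{cor}\label{c7}
Let $0<\ee\le1/4$ and $s\ge1$, and let $\bT$ have dimension $d$ and height $h\ge\ee^{-p(d,s)}$. If $\int\mu(A_{\bt})\,d\nu_{\bT}(\bt)\ge\ee$, then there is $\bS\in\strong_s(\bT)$ with
\[ \mu\Big(\bigcap_{\bs\in\otimes\bS}A_{\bs}\Big)\ge\ee^{p(d,s)}. \]
\end{cor}

\begin{proof}
Let $\ee_j=\ee^{8^{d(2^j-1)}}$ and $\mathcal A_0=\mathcal A$, so that $w(\mathcal A_0)\ge\ee_0h$. Applying Lemma \ref{l6} in the dimensions $d,2d,\dots,d2^{s-1}$, we get points as in \eqref{e5} such that $\mathcal A_{j+1}=\mathcal A_j/\bt_j$ has weight at least $\ee_{j+1}h$. Let $\bS$ be the corresponding subtree. Every event of $\mathcal A_s$ is contained in $\bigcap_{\bs\in\otimes\bS}A_{\bs}$, and one of them has measure at least $\ee_s\ge\ee^{p(d,s)}$.
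\end{proof}

When $\Omega$ is a singleton, a family of events is just a set of points. We shall use Lemma \ref{l6} and Corollary \ref{c7} in this case too.

\subsection{Colorings of forks}

The next lemma is the case of height $2$ of Milliken's Theorem, with an elementary bound.

\begin{lem}\label{l8}
Let $d\ge1$, $s\ge2$ and $R\ge4$, and set
\[ J=R^{p(d,s)},\qquad M=M(d,s,R)=R^{16^{d2^J}}. \]
If $\bT$ has dimension $d$ and height $M$, then every $R$-coloring of $\strong_2(\bT)$ is constant on $\strong_2(\bS)$ for some $\bS\in\strong_s(\bT)$.
\end{lem}

\begin{proof}
Put $d_j=d2^j$, $\ee_0=1/R$ and $\ee_{j+1}=\ee_j^{16^{d_j}}$; thus $1/\ee_J\le M$. We choose points $\bt_0,\dots,\bt_{J-1}$ as in \eqref{e5}, forming a subtree $\bR\in\strong_J(\bT)$, together with sets $D_j\subseteq\otimes\bT_j$ of weight at least $\ee_jM$. We start with $D_0=\otimes\bT$.

Given $D_j$, Lemma \ref{l6} provides $\bt_j\in D_j$ such that the set $D'$ of points of $\bT_j/\bt_j$ all of whose corners lie in $D_j$ has weight at least $\ee_j^{8^{d_j}}M$. For $\by\in D'$ and each of the $2^{jd}$ points $\bs\in\otimes\bR(j)$, the entries of $\by$ above $\bs$ are the leaves of a fork with root $\bs$. Classify the points $\by\in D'$ by the colors of these forks, and let $D_{j+1}$ be a class of maximal weight. Since $R^{-2^{jd}}\ge\ee_j^{2^{d_j}}$, this weight is at least $\ee_{j+1}M$. Denote by $\gamma(\bs)$ the color that this class prescribes for the root $\bs$.

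Consider a fork of $\bR$ with root $\bs\in\otimes\bR(j)$ and leaves at level $j'>j$. By passing $j'-j-1$ times to a corner, we obtain from $\bt_{j'}\in D_{j'}$ a point of $D_{j+1}$ having all these leaves among its entries. So the fork has color $\gamma(\bs)$.

Finally, some color class of $\gamma$ has $\nu_{\bR}$-measure at least $1/R$. By Corollary \ref{c7} and the choice of $J$, it contains $\otimes\bS$ for some $\bS\in\strong_s(\bR)$.
\end{proof}

\subsection{Proof of Proposition \ref{p4}}

We lower the ranks of all tests simultaneously.

\begin{lem}\label{l9}
There is an absolute constant $c_1$ with the following property. Let $s\ge n\ge4$ and $d,g\in[n]$. Let $\bT_1,\dots,\bT_g$ have dimension $d$ and height at least $\tw_{c_1}(s)$, and let $\Phi$ be a family of at most $n$ tests with values in $[n]$. Then there are $\bS_i\in\strong_s(\bT_i)$ such that, on $(\bS_1,\dots,\bS_g)$, every $\varphi\in\Phi$ of rank $0$ is constant, and every other $\varphi\in\Phi$ depends only on its arguments of index less than $\max G(\varphi)$.
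\end{lem}

\begin{proof}
Let $\lambda(\varphi)=\max G(\varphi)$, with $\lambda(\varphi)=0$ if $G(\varphi)=\varnothing$. Set
\[ R=n^{n4^{dsg}},\quad M=M(d,s,R),\quad p=p(d,M),\quad \eta=R^{-1}2^{-d2^M},\quad \ee_i=\eta^{(p+1)^i}. \]
By \S 2.1 we can fix $c_1$ so that $1/\ee_g\le\tw_{c_1}(s)$. Let $\Omega_i=\prod_{j>i}\otimes\bT_j$, equipped with the product of the measures $\nu_{\bT_j}$; the space $\Omega_g$ is a singleton. For $i=0,\dots,g$ we shall find $\bS_1,\dots,\bS_i$ and a set $D_i\subseteq\Omega_i$ of measure at least $\ee_i$ with the following property.
\begin{enumerate}
\item[($*_i$)] Let $\varphi\in\Phi$ with $\lambda(\varphi)\le i$. If the first $i$ arguments of $\varphi$ are taken from $\bS_1,\dots,\bS_i$ and the tuple of the remaining ones lies in $D_i$, then the value of $\varphi$ depends only on the arguments of index less than $\lambda(\varphi)$.
\end{enumerate}
The case $i=g$ is the lemma. For $i=0$, the pigeonhole principle gives a set $D_0$ of measure at least $n^{-n}\ge\ee_0$ on which all tests of rank $0$ are constant.

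Suppose that ($*_{i-1}$) holds. For $\bt\in\otimes\bT_i$ consider the event
\[ A_{\bt}=\{\omega\in\Omega_i:(\bt,\omega)\in D_{i-1}\}. \]
The average measure of these events is at least $\ee_{i-1}$, and the height of $\bT_i$ is at least $\ee_{i-1}^{-p}$. By Corollary \ref{c7}, there is $\bR\in\strong_M(\bT_i)$ such that $E=\bigcap_{\bt\in\otimes\bR}A_{\bt}$ has measure at least $\ee_{i-1}^p$.

Fix $\omega\in E$. Color each fork $\bF$ of $\bR$ by the list of all values $\varphi(z,\bF,\omega)$, where $\varphi\in\Phi$ has $\lambda(\varphi)=i$ and $z$ runs over all choices of its first $i-1$ arguments from $\bS_1,\dots,\bS_{i-1}$. The list has at most $n4^{dsg}$ entries, so there are at most $R$ colors. Lemma \ref{l8} gives a member of $\strong_s(\bR)$ whose forks all have the same color.

Since $|\strong_s(\bR)|\le2^{d2^M}$, there are at most $1/\eta$ possibilities for this subtree and this color. Hence both are the same for all $\omega$ in a set $D_i\subseteq E$ of measure at least $\eta\ee_{i-1}^p\ge\ee_i$. Let $\bS_i$ be the common subtree. For tests with $\lambda(\varphi)=i$, property ($*_i$) holds by this choice. For tests with $\lambda(\varphi)<i$, it follows from ($*_{i-1}$), because $\otimes\bS_i\times D_i\subseteq D_{i-1}$.
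\end{proof}

After an application of Lemma \ref{l9}, a test $\varphi$ of positive rank ignores the argument of index $\max G(\varphi)$. We may therefore remove this index from $G(\varphi)$ and regard $\varphi$ as a test of smaller rank. If the initial height is at least $\tw_{c_1(k+1)}(n)$, then $k+1$ applications give subtrees of height $n$ on which all tests are constant. Choosing any fork in each of them proves Proposition \ref{p4}, with $c=2c_1$. \qed

\section{Systems and their lifts}

From now on $A,B,k,m$ and $r$ are fixed, and $N=R_k(m,r)$. For an $m$-element set $L\subseteq[N]$, let $B_L$ be the copy of $B$ on $L$ given by the increasing bijection. For $S\subseteq L$, let $B_L[S]$ be the substructure induced on $S$.

\subsection{Definition and an example}

\begin{defn}\label{d10}
A \emph{system} is a non-empty finite set $X$, whose elements are called \emph{cells}, together with the following data. Each cell $x$ has a \emph{support} $L(x)$, which is an $m$-element subset of $[N]$. For each non-empty $S\subseteq L(x)$ it has an object $x|S$, its \emph{face over $S$}. We require that $x|S=x'|S'$ imply $S=S'$ and $x|U=x'|U$ for every non-empty $U\subseteq S$.

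The system is \emph{Ramsey} if for every $r$-coloring of the faces over $k$-element sets there is a cell $x$ such that all faces $x|K$ with $B_{L(x)}[K]\cong A$ have the same color.
\end{defn}

We say that a cell \textit{contains} its faces, and that $x$ and $x'$ \textit{agree on $S$} if $x|S=x'|S$. A face over a singleton $\{i\}$ is a \textit{vertex}, and $i$ is its \textit{position}. By the definition, a face over $S$ has a well-defined vertex at each position in $S$. However, distinct faces may have the same vertices. Let $\|X\|$ be the number of cells plus the number of faces.

Our initial system $X_0$ has as cells the $m$-element sets $L\subseteq[N]$, each being its own support. Its faces are
\begin{equation}\label{e6}
L|S=\begin{cases}(S,B_L[S])&\text{if }|S|\le k,\\ (S,L)&\text{if }|S|>k.\end{cases}
\end{equation}
Over each $k$-element set there is at most one face carrying a copy of $A$. Hence $X_0$ is Ramsey, by the choice of $N$.

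\subsection{The lift of a system}

Let $X$ be a system. For a face $\tau$ and a cell $x$, put $\beta_\tau(x)=1$ if $x$ contains $\tau$, and $\beta_\tau(x)=0$ otherwise.

\begin{defn}\label{d11}
Let $v$ be a vertex with position $i$, let $\tau$ be a face, and let $\sigma$ be a face over $S$. The pair $(v,\tau)$ is \emph{visible from $\sigma$} if $\beta_\tau(x)=\beta_\tau(x')$ whenever $x$ and $x'$ are cells which contain both $v$ and $\sigma$ and agree on $S\cup\{i\}$.
\end{defn}

Two properties follow directly from the definition.
\begin{enumerate}
\item[($\mathcal P$1)] If $U\subseteq S$, then every pair visible from $x|U$ is visible from $x|S$.
\item[($\mathcal P$2)] If $v$ is a vertex of $\sigma$ and $(v,\tau)$ is visible from $\sigma$, then $\beta_\tau$ is constant on the cells containing $\sigma$.
\end{enumerate}

Let $n=\|X\|+r$. Let $\bT$ be a vector dyadic tree whose coordinates are indexed by the faces of $X$ and whose height is the number $\tw_{ck}(n)$ of Proposition \ref{p4}.

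The \textit{lift} $X^+$ of $X$ is defined as follows. Its cells are the pairs $y=(x,(\bF_v)_v)$, where $x\in X$ and $\bF_v=(F_{v,\tau})_\tau$ is a fork of $\bT$ for every vertex $v$ of $X$. The support of $y$ is $L(x)$. The \textit{mark} of $y$ at the pair $(v,\tau)$ is the leaf
\begin{equation}\label{e7}
t_{v,\tau}(y)=F_{v,\tau}^{\beta_\tau(x)}.
\end{equation}
The face $y|S$ consists of three pieces of information:
\begin{enumerate}
\item[(i)] the face $x|S$;
\item[(ii)] the forks $\bF_v$, for all vertices $v$ of $x|S$;
\item[(iii)] the marks $t_{v,\tau}(y)$, for all pairs $(v,\tau)$ visible from $x|S$.
\end{enumerate}
By ($\mathcal P$1), $X^+$ is a system. The \textit{projection} $\pi$ sends $y$ to $x$ and $y|S$ to $x|S$. Informally, the mark $t_{v,\tau}(y)$ encrypts the bit $\beta_\tau(x)$, and the key $\bF_v$ is available only to faces lying over $v$.

\begin{lem}\label{l12}
If $X$ is Ramsey, then so is $X^+$.
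\end{lem}

\begin{proof}
Let $\chi$ be an $r$-coloring of the faces of $X^+$ over $k$-element sets. Take one copy of $\bT$ for each vertex of $X$. For each face $\sigma$ of $X$ over a $k$-element set we define a test $\varphi_\sigma$ of rank $k$. It reads a fork $\bF_v$ for each vertex $v$ of $\sigma$, and a point $(t_{v,\tau})_\tau$ for every other vertex $v$.

If $v$ is a vertex of $\sigma$ and $(v,\tau)$ is visible from $\sigma$, put $t_{v,\tau}=F_{v,\tau}^{\beta}$, where $\beta$ is the constant given by ($\mathcal P$2). Now $\sigma$, the forks at its vertices, and the nodes $t_{v,\tau}$ at the pairs visible from $\sigma$ form a triple as in (i)--(iii). The value of $\varphi_\sigma$ is the color of this triple if it is a face of $X^+$, and is $1$ otherwise.

By Proposition \ref{p4}, there are forks $(\bF_v)_v$ on which every $\varphi_\sigma$ takes a constant value $\chi_0(\sigma)\in[r]$. Let $x\in X$ and $y=(x,(\bF_v)_v)$. For each $v$, the marks $(t_{v,\tau}(y))_\tau$ form a point of $\bF_v$. Consequently $\chi(y|K)=\chi_0(x|K)$ for every $k$-element set $K\subseteq L(x)$. It remains to choose $x$ by applying the Ramsey property of $X$ to $\chi_0$.
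\end{proof}

Define $X_{j+1}=X_j^+$ for $j\ge0$. All these systems are Ramsey. If $h=\tw_{ck}(n)$, then $X^+$ has at most $n4^{hn^2}$ cells, each with $2^m-1\le n$ faces. So $\|X^+\|+r\le\tw_{c_2k}(\|X\|+r)$. Together with \eqref{e4}, this gives
\begin{equation}\label{e8}
\|X_j\|\le\tw_{c_3k(j+1)}(m+r).
\end{equation}

\subsection{Closed chains of cells}

Everything we need to know about the way cells of $X^+$ overlap follows from the next lemma.

\begin{lem}\label{l13}
Let $v$ be a vertex and $\tau$ a face of $X$, and let $y_0,\dots,y_l\in X^+$. Assume that $y_0$ and $y_l$ have a common vertex which projects to $v$. Assume also that for each $j\in[l]$ the cells $y_{j-1}$ and $y_j$ have a common face $\sigma_j$ such that $(v,\tau)$ is visible from $\pi(\sigma_j)$. Then $\pi(y_0)$ contains $\tau$ if and only if $\pi(y_l)$ does.
\end{lem}

\begin{proof}
By (iii), all the cells $y_j$ have the same mark at $(v,\tau)$. By (ii), $y_0$ and $y_l$ have the same fork $\bF_v$. Since $F^0_{v,\tau}\ne F^1_{v,\tau}$, the claim follows from \eqref{e7}.
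\end{proof}

\begin{cor}\label{c14}
The lift has the following properties.
\begin{enumerate}
\item[(a)] If $y,y'\in X^+$ agree on $S$ and agree on $\{i\}$, then $\pi(y)$ and $\pi(y')$ agree on $S\cup\{i\}$.
\item[(b)] Let $v,w$ be vertices and $\sigma$ a face of $X^+$. If any two of them are contained in a common cell of $X^+$, then some cell of $X$ contains $\pi(v)$, $\pi(w)$ and $\pi(\sigma)$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $x=\pi(y)$. The pair $\big(x|\{i\},\,x|(S\cup\{i\})\big)$ is visible from $x|S$. Apply Lemma \ref{l13} to the chain $y,y'$.

(b) Suppose there is no such cell. Then $\beta_{\pi(w)}$ vanishes on all cells containing $\pi(v)$ and $\pi(\sigma)$, so $(\pi(v),\pi(w))$ is visible from $\pi(\sigma)$. This pair is also visible from $\pi(w)$. Choose $y_0$ containing $v$ and $w$, $y_1$ containing $w$ and $\sigma$, and $y_2$ containing $\sigma$ and $v$. By Lemma \ref{l13}, $\pi(y_2)$ contains $\pi(w)$. It also contains $\pi(v)$ and $\pi(\sigma)$, a contradiction.
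\end{proof}

\section{Proof of Theorem \ref{t1} and its consequences}

A \textit{clique} of a system is a non-empty set $W$ of vertices any two of which are contained in a common cell. Distinct vertices of a clique have distinct positions; let $P(W)$ be the set of these positions. We use the word ``projection'' for the iterates of $\pi$ as well.

\begin{lem}\label{l15}
Let $t\ge2$ and $b\ge2(t-2)$, and let $W$ be a clique of $X_b$ with $|W|\le t$. Then the projection of $W$ to $X_{b-2(t-2)}$ is contained in a single cell.
\end{lem}

\begin{proof}
For a set $S$ with $|S|\ge2$ write $S^-=S\setminus\{\min S\}$. For $l\le b$, a \textit{$j$-frame} in $X_l$ is a family of cells $x_S\in X_l$, indexed by the sets $S\subseteq P(W)$ with $1\le|S|\le j$, such that
\begin{enumerate}
\item[(C1)] $x_S$ contains the projections of the vertices of $W$ with positions in $S$, and
\item[(C2)] $x_S$ and $x_{S^-}$ agree on $S^-$ whenever $|S|\ge2$.
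\end{enumerate}
Since $W$ is a clique, there is a $2$-frame in $X_b$. It suffices to show that a $j$-frame $(x_S)$ in $X_l$, where $j,l\ge2$, yields a $(j+1)$-frame in $X_{l-2}$.

For $|S|\le j$ we use the cells $\pi^2(x_S)$. Write a $(j+1)$-element subset of $P(W)$ as $\{i,i'\}\cup U$, where $i<i'<\min U$. Let $v$ and $w$ be the projections to $X_l$ of the vertices of $W$ with positions $i$ and $i'$, and let $\sigma=x_U|U$. By (C1) and (C2), the cells $x_{\{i,i'\}}$, $x_{\{i\}\cup U}$ and $x_{\{i'\}\cup U}$ show that $v,w,\sigma$ satisfy the hypothesis of Corollary \ref{c14}(b). So some $z\in X_{l-1}$ contains $\pi(v)$, $\pi(w)$ and $\pi(\sigma)$.

The cells $z$ and $\pi(x_{\{i'\}\cup U})$ agree on $U$ and on $\{i'\}$. By Corollary \ref{c14}(a), their projections to $X_{l-2}$ agree on $\{i'\}\cup U$. Hence we may assign $\pi(z)$ to the set $\{i,i'\}\cup U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
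Set
\[ t=\min\{q,k+2\},\qquad a=t-1,\qquad b=a+2(t-2). \]
Let $W$ be a clique of $X_b$. We say that an $m$-element set $L\subseteq[N]$ \textit{fits} $W$ if, for every non-empty $W'\subseteq W$ with $|W'|\le k+1$, the projection of $W'$ to $X_a$ is contained in a cell with support $L$. In this case $P(W)\subseteq L$, and $L$ fits every non-empty subset of $W$.

\begin{claim}\label{cl16}
Let $W$ be a clique of $X_b$ with $|W|\le q$. Then some $L$ fits $W$, and the structure $B_L[P(W)]$ is the same for all such $L$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $L$ and $L'$ fit $W$, and suppose first that $|W|\le k+1$. Then $|W|\le t$. There are two cells of $X_a$, with supports $L$ and $L'$, which agree on $\{i\}$ for every $i\in P(W)$. Applying Corollary \ref{c14}(a) $|W|-1\le a$ times, we see that their projections to $X_0$ agree on $P(W)$. By \eqref{e6}, we have $B_L[P(W)]=B_{L'}[P(W)]$, and even $L=L'$ if $|W|=k+1$. Passing to a subset, we get $L=L'$ whenever $|W|\ge k+1$. This proves the second assertion.

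If $|W|\le t$, then the support of the cell given by Lemma \ref{l15} fits $W$. Otherwise $t<|W|\le q$, so $t=k+2$. Each $(k+2)$-element subset of $W$ is then fitted by some set $L$. If two such subsets share $k+1$ vertices, their fitting sets coincide, by the previous paragraph. Any two such subsets are connected by exchanging one vertex at a time. Hence a single $L$ fits all of them, and this $L$ fits $W$.
\end{proof}

We define $C$ on the set of vertices of $X_b$. Order it linearly so that vertices with smaller position come first. A tuple belongs to a given relation of $C$ if and only if the set $W$ of its entries is a clique and the corresponding tuple of positions belongs to this relation in $B_L$, where $L$ fits $W$. All arities are at most $q$, so this is well-defined by Claim \ref{cl16}.

The vertices of a cell $x\in X_b$ form a clique which is fitted by $L(x)$. Therefore the position map is an isomorphism from the substructure they induce onto $B_{L(x)}$. Given an $r$-coloring of the copies of $A$ in $C$, give each face over a $k$-element set the color of its vertex set if this set induces a copy of $A$, and an arbitrary color otherwise. As $X_b$ is Ramsey, we conclude that $C\to(B)^A_r$.

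Let $W$ induce an irreducible substructure of $C$, with $1\le|W|\le q$. Then $W$ is a clique. By Claim \ref{cl16} some $L$ fits $W$, and hence all its non-empty subsets. So the position map embeds this substructure into $B_L$.

Finally, $b+1=3t-4\le5\min\{k,q\}$, and \eqref{e1} follows from \eqref{e8}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $q\ge2$ bound the arities of the symbols and the sizes of the members of $\mathcal F$. If $B\in\forb(\mathcal F)$, then the structure $C$ given by Theorem \ref{t1} also lies in $\forb(\mathcal F)$. This gives the upper bound with $c_{\mathcal F}=cq$.

For the lower bound, take a one-vertex member of $\forb(\mathcal F)$, and let $A$ and $B$ be ordered disjoint unions of $k$ and $m$ copies of it. Their non-empty irreducible substructures are single vertices, so $A,B\in\forb(\mathcal F)$. Every $k$-element subset of $B$ induces a copy of $A$. Hence $C\to(B)^A_r$ implies $|C|\ge R_k(m,r)$.
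\end{proof}

\section{Metric spaces}

\subsection{Proof of Theorem \ref{t3}}

We regard $A$ and $B$ as structures with one binary relation for each non-zero distance, and consider the systems $X_j$ of \S 4. As in \cite{Ne}, we remove the non-metric cycles in order of increasing length.

Let $j\ge1$. Two distinct vertices $v,w$ of $X_j$ are \textit{adjacent} if some cell $x$ contains both. In this case let $\rho(v,w)$ be the distance between their positions in $B_{L(x)}$. By Corollary \ref{c14}(a) and \eqref{e6}, it does not depend on $x$. The projection from $X_{j+1}$ to $X_j$ preserves adjacency and $\rho$.

A \textit{bad cycle of order $l\ge2$} is a cycle $v_0,\dots,v_l$ in the adjacency graph such that
\[ \rho(v_0,v_l)>\sum_{i=1}^l\rho(v_{i-1},v_i). \]
Its order is necessarily less than $\Delta$.

\begin{lem}\label{l17}
For every $j\ge1$ the system $X_j$ has no bad cycle of order at most $j$.
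\end{lem}

\begin{proof}
The case $j=1$ is vacuous. Assume the statement for $j$, and let $w_0,\dots,w_l$ be a bad cycle of $X_{j+1}$ with $l\le j+1$. Put $v_i=\pi(w_i)$. The walk $v_0,\dots,v_l$ contains a path from $v_0$ to $v_l$ of total length less than $\rho(v_0,v_l)$. This path has at least two edges, so it gives a bad cycle of $X_j$. By the inductive assumption, $l=j+1$ and $v_0,\dots,v_l$ is itself a bad cycle of the least possible order.

This cycle has no chord. Indeed, let $v_av_b$ be a chord with $a<b$. If $\rho(v_a,v_b)$ exceeds the length of the path $v_a,\dots,v_b$, then this path gives a bad cycle of smaller order. Otherwise we get one by replacing this path with the chord.

It follows that for $2\le i\le l$ no cell of $X_j$ contains $v_0$, $v_1$ and $v_i$. Such a cell would violate the triangle inequality in $B$ if $l=2$, and would provide a chord if $l\ge3$. So the pair $(v_0,v_1)$ is visible from each of $v_2,\dots,v_l$. It is also visible from $v_1$.

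Choose cells $y_i\in X_{j+1}$ containing $w_i$ and $w_{i+1}$ for $0\le i\le l$, where $w_{l+1}=w_0$. By Lemma \ref{l13}, the cell $\pi(y_l)$ contains $v_1$. It also contains $v_0$ and $v_l$, a contradiction.
\end{proof}

By Lemma \ref{l17}, the system $X_\Delta$ has no bad cycles. Let $C$ be its set of vertices, ordered as in \S 5. Define the distance between two vertices to be the minimum of $\Delta$ and the $\rho$-lengths of all paths joining them. This is a metric with non-zero values in $[1,\Delta]$. It coincides with $\rho$ on adjacent pairs, since there are no bad cycles. Thus the vertices of every cell form a copy of $B$. Since $X_\Delta$ is Ramsey, we have $C\to(B)^A_r$, and the bound on $|C|$ follows from \eqref{e8}. \qed

\subsection{Comments}

We have not optimized the constants, and when $A$ is a single edge the bounds in \cite{ACDFM,CDLRS,RRS} are much better than ours. Uniformly over all languages and forbidden families, our results place the tower height between $k-1$ and $O(k^2)$; we do not know its true order. We also do not know whether the height in Theorem \ref{t3} can be made independent of $\Delta$.

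\end{document}
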